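\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\IN}{\mathbb N}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\WF}{\mathrm{WF}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Wave front set of a hyperbolic fundamental solution]{The wave front set of the fundamental solution of a hyperbolic operator}
\author{Claude}
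\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the forward fundamental solution of a hyperbolic operator $P(D)$ with constant coefficients. The localization theorem of Atiyah, Bott and G{\aa}rding gives inner and outer bounds for the singularities of $E$, neither of which is exact in general. We prove an exact formula, for characteristics of any multiplicity and with lower order terms. A point $(x,\xi)$ lies in the wave front set of $E$, smooth or analytic, if and only if $x$ lies in the support of some coefficient of the asymptotic expansion of $e^{-i\lambda\langle x,\xi\rangle}E$ as $\lambda\to+\infty$. The number of coefficients needed is bounded in terms of the dimension and the order of $P$. The proof rests on a plane wave formula, which expresses $E$ by subanalytic functions and their logarithms, and on a theorem showing that the analytic wave front set of such a distribution can be tested on a single ray of frequencies.
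\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This article concerns the singularities of the forward fundamental solution $E$ of an operator $P(D)$ on $\IR^n$ that has constant coefficients and is hyperbolic in the sense of G{\aa}rding. The classical way to find these singularities is localization. Given a real covector $\xi\neq0$, the leading coefficient of $P(\lambda\xi+\zeta)$, as a polynomial in $\lambda$, is a hyperbolic polynomial $P_\xi(\zeta)$. Let $E_\xi$ be its forward fundamental solution, and let $K_\xi$ be the closed convex hull of $\supp E_\xi$. The results of Atiyah, Bott and G{\aa}rding \cite{ABG1}, in microlocal form (see \cite[Ch.\,XII]{H2}), say that
\begin{equation}\label{eq:ABG}
\bigcup_{\xi\ne0}\supp E_\xi\times\{\xi\}\ \subset\ \WF(E)\ \subset\ \WF_A(E)\ \subset\ \bigcup_{\xi\neq0}K_\xi\times\{\xi\},
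\end{equation}
where $\WF$ and $\WF_A$ are the smooth and analytic wave front sets. The first and last inclusions can both be strict. This leaves the problem of finding the wave front set exactly.

The distribution $E_\xi$ is the leading coefficient of an asymptotic expansion of $e^{-i\lambda\langle x,\xi\rangle}E$ in powers of $1/\lambda$, and the supports of the other coefficients also contribute to $\WF(E)$. We prove that these contributions account for all of $\WF_A(E)$, for every hyperbolic operator. The equality holds for each $\xi$ separately, no closure has to be taken, and a bounded number of coefficients suffices (Theorem \ref{thm:main}). That number necessarily grows with $n$, already for operators of order three (Example \ref{ex:cubic}).

The study of the singularities of $E$ goes back to Herglotz and Petrovsky; see \cite{ABG1,ABG2}. The use of the full expansion to improve the inner bound in \eqref{eq:ABG} is due to Tsuji \cite{Ts1,Ts2}; see also Wakabayashi \cite{Wa}. These papers are largely concerned with mixed problems. H\"ormander \cite{H92} made a detailed study of $\WF(E)$ when the characteristics are at most double. For arbitrary multiplicities, the problem has to our knowledge remained open; cf.\ the discussion by Uchida \cite{U}. Andronikof \cite{An} proved that $\WF=\WF_A$ for regular holonomic distributions. His theorem applies to $E$ at least when $P$ is homogeneous, but it does not locate the singularities. The main point of Theorem \ref{thm:main} is therefore the second equality in \eqref{eq:main}.

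Our methods come from subanalytic geometry. We show that $E$ is locally a derivative of a function built from subanalytic functions and their logarithms, even when $P$ has lower order terms (Theorem \ref{thm:constr}). For distributions of this kind, we show that polynomial decay of the localized Fourier transforms on one ray forces microlocal analyticity (Theorem \ref{thm:ray}). We rely on the integration theorem of Cluckers and Miller \cite{CM}, and on the version of Tamm's theorem due to Kaiser and Opris \cite{KO}.

\subsection{The localization theorem}\label{subsec:loc}
Let $n\geq2$ and $D=-i\partial$. Write a complex polynomial of degree $m$ on $\IR^n$ as $P=p_m+\cdots+p_0$, with $p_k$ homogeneous of degree $k$. It is \emph{hyperbolic} with respect to $N\in\IR^n\setminus0$ if $p_m(N)\neq0$ and there is $\tau_0$ such that $P(\eta-i\tau N)\neq0$ for all $\eta\in\IR^n$ and $\tau>\tau_0$. In this case, for any polynomial $Q$, we define a distribution $\cE(Q/P)$ by
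\begin{equation}\label{eq:FL}
\langle\cE(Q/P),\varphi\rangle=(2\pi)^{-n}\int_{\IR^n-i\tau N}\frac{Q(\zeta)}{P(\zeta)}\,\widehat\varphi(-\zeta)\,d\zeta,\qquad\varphi\in\cC^\infty_c(\IR^n),
\end{equation}
where $\widehat\varphi(\zeta)=\int e^{-i\langle x,\zeta\rangle}\varphi(x)\,dx$. The integral is independent of $\tau$, for large $\tau$. Then $E=\cE(1/P)$ is the fundamental solution supported in $\{\langle x,N\rangle\geq0\}$, and $\cE(Q/P)=Q(D)E$.

\begin{definition}\label{def:loc}\emph{Higher localizations.}
Let $u=\cE(Q/P)$, where $\deg Q\leq q$, and let $\xi\in\IR^n\setminus0$. Consider the Laurent expansion at $\lambda=\infty$,
\[
\frac{Q(\lambda\xi+\zeta)}{P(\lambda\xi+\zeta)}=\sum_{j\geq-q}R_{\xi,j}(\zeta)\,\lambda^{-j}.
\]
Each $R_{\xi,j}$ is a polynomial divided by a power of the hyperbolic polynomial $P_\xi$. The \emph{localizations} of $u$ at $\xi$ are the distributions $u_{\xi,j}:=\cE(R_{\xi,j})$.
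\end{definition}

The first nonzero localization of $E$ at $\xi$ is the distribution $E_\xi$ of \eqref{eq:ABG}.

\begin{theorem}[Exact localization]\label{thm:main}
For all $n,m,q$, there is an integer $J$ with the following property. Let $P$ be a hyperbolic polynomial of degree $m$ on $\IR^n$, let $Q$ be a polynomial of degree at most $q$, and let $u=\cE(Q/P)$. Then
\begin{equation}\label{eq:main}
\WF_A(u)=\WF(u)=\bigcup_{\xi\neq0}\ \bigcup_{j\leq J}\ \supp u_{\xi,j}\times\{\xi\}.
\end{equation}
\end{theorem}

\begin{corollary}[Uniform bound on the order of a singularity]\label{cor:sob}
In Theorem \ref{thm:main}, if $u$ belongs to the Sobolev space $H^{J+1}$ microlocally at $(x,\xi)$, then $(x,\xi)\notin\WF_A(u)$.
\end{corollary}

\begin{remarks}\label{rem:main}
(1) The numerator $Q$ allows us to treat systems. If $A(\zeta)$ is a square polynomial matrix with hyperbolic determinant, then the forward fundamental matrix of $A(D)$ is $\cE(A^{-1})$, and the theorem applies to each entry.

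\smallskip\noindent
(2) The polynomial $P_\xi$ is invariant under translation by $\xi$. So the theorem reduces the problem of singularities to finitely many problems of supports, with denominators in fewer variables. The latter belong to the theory of lacunas, which we do not address. Our proof gives no explicit value for $J$.
\end{remarks}

\subsection{Constructible distributions}\label{subsec:constr}
Throughout the article, \emph{subanalytic} means globally subanalytic. Following \cite{CM}, a function on a subanalytic set is \emph{constructible} if it belongs to the $\IC$-algebra generated by the real subanalytic functions and the logarithms of the positive ones.

\begin{definition}\label{def:family}\emph{Constructible family of distributions.}
Let $\Pi$ be a subanalytic set. A family $(u_\mu)_{\mu\in\Pi}$ of distributions on $\IR^n$ is \emph{constructible} if
\begin{equation}\label{eq:family}
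u_\mu=\sum_{|\alpha|\leq k}\partial^\alpha f_\alpha(\,\cdot\,,\mu),
\end{equation}
where each $f_\alpha$ is constructible on $\IR^n\times\Pi$, and $f_\alpha(\,\cdot\,,\mu)$ is bounded for each $\mu$. When $\Pi$ is a point, we speak of a \emph{constructible distribution}.
\end{definition}

\begin{theorem}[Constructibility of the fundamental solution]\label{thm:constr}
If $P$ is hyperbolic, then $\cE(Q/P)$ coincides on every ball with a constructible distribution.
\end{theorem}

Proposition \ref{prop:family} gives a version that is uniform in $P$ and $Q$.

\begin{theorem}[Testing analyticity on a single ray]\label{thm:ray}
For every constructible family $(u_\mu)_{\mu\in\Pi}$, there is $M\in\IN$ with the following property. Let $\mu\in\Pi$, $\xi\in\IR^n\setminus0$, and let $U\subset\IR^n$ be open. Suppose that, for every $\varphi\in\cC_c^\infty(U)$,
\begin{equation}\label{eq:decay}
\widehat{\varphi u_\mu}(\lambda\xi)=O(\lambda^{-M}),\qquad\lambda\to+\infty.
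\end{equation}
Then $(x,\xi)\notin\WF_A(u_\mu)$, for all $x\in U$.
\end{theorem}

Aizenbud, Cluckers, Raibaut and Servi \cite{ACRS} have studied a larger class of distributions, which is stable under Fourier transformation. It contains nonzero smooth functions with compact support, so Theorem \ref{thm:ray} does not extend to it.

\begin{remark}\label{rem:outline}\emph{Outline of the argument.}
On the plane spanned by $N$ and a spatial direction, the principal part of $P$ splits into real linear factors. Hyperbolicity makes $1/P$ a power series in the reciprocals of these factors, with a radius of convergence that does not shrink when roots collide. After inverse Laplace transformation, the lower order terms appear only through an entire function of bounded semialgebraic arguments. This gives Theorem \ref{thm:constr} (Section \ref{sec:plane}).

The difficulty in Theorem \ref{thm:ray} is that the hypothesis involves smooth cut-off functions, and these are not constructible. We use semialgebraic cut-offs of finite smoothness and variable radius. Their averages over the radius are smooth, and a Puiseux expansion carries the hypothesis from the averages to a generic radius. Tamm's theorem then continues a Cauchy transform of $u_\mu$ across the real axis (Section \ref{sec:ray}).
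\end{remark}

\section{Necessity of the higher localizations}\label{sec:ex}

It is known that neither bound in \eqref{eq:ABG} is exact; see \cite{ABG1,H92}. The following example illustrates this, and gives a lower bound for $J$.

\begin{example}\label{ex:cubic}
Let $n=2l+1$, $l\geq2$, and $N=e_1$. For $c\in\IC$, set
\[
P(\zeta)=(\zeta_1+\zeta_n)W(\zeta)-c,\qquad W(\zeta)=\zeta_1^2-\zeta_2^2-\cdots-\zeta_{2l}^2.
\]
Since $|p_3(\eta-i\tau N)|\geq\tau^3$, the polynomial $P$ is hyperbolic. Take $\xi=e_n$. Then $P_\xi=W$, and
\[
\frac1{P(\lambda\xi+\zeta)}=\sum_{k\geq1}\frac{c^{k-1}}{(\lambda+\zeta_1+\zeta_n)^k\,W(\zeta)^k}.
\]
So, for $j\geq1$, $R_{\xi,j}$ is the sum of $c^{j-1}W^{-j}$ and polynomial multiples of the $c^{k-1}W^{-k}$, $k<j$.

Let $C\subset\IR^{2l}$ be the solid forward light cone. By the formulas of M.~Riesz, the forward fundamental solution of $W(D)^k$ on $\IR^{2l}$ has support $\partial C$ if $k<l$, and is a nonzero constant inside $C$ if $k=l$.

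If $c=0$, every $E_{\xi,j}$ is supported in $\partial C\times\{0\}$. The fibre of $\WF_A(E)$ over $\xi$ is then smaller than $K_\xi=C\times\{0\}$. If $c\neq0$, the fibre is all of $C\times\{0\}$, but the interior of $C$ first appears in $\supp E_{\xi,l}$. Thus $\WF(E)$ depends on the lower order terms, and $J\geq(n-1)/2$ when $n\geq5$ is odd and $m=3$.
\end{example}

\begin{example}\label{ex:heat}
Formula \eqref{eq:FL} also defines the forward fundamental solution of the heat operator. This solution is smooth but not analytic at the nonzero points of $\{\langle x,N\rangle=0\}$. Theorems \ref{thm:main} and \ref{thm:constr} therefore fail without the condition $p_m(N)\neq0$.
\end{example}

\section{Hyperbolic polynomials and constructible functions}\label{sec:background}

From now on, we choose linear coordinates with $N=e_1$, and we set $\nu=n-1$.

\subsection{Hyperbolic polynomials}\label{subsec:hyp}
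Let $P$ be hyperbolic of degree $m$, and let $\widetilde P=(\sum_\alpha|\partial^\alpha P|^2)^{1/2}$. We use the following facts; see \cite[\S3]{ABG1}, \cite[\S12.4]{H2}.
\begin{enumerate}
\item For each $\omega\in\IR^\nu$, the roots of $z\mapsto p_m(z,\omega)$ are real.
\item For each large $\tau$, there is $C_\tau$ such that $\widetilde P(\eta)\leq C_\tau|P(\eta-i\tau N)|$ on $\IR^n$.
\item Each $P_\xi$ is hyperbolic with respect to $N$ (possibly a nonzero constant).
\item (Svensson \cite{Sv}.) Each $p_k$ is weaker than $p_m$. Equivalently, there is $B$ such that $|p_k(\eta+iN)|\leq B|p_m(\eta+iN)|$ on $\IR^n$, for $k<m$.
\end{enumerate}
By homogeneity, (4) means that
\begin{equation}\label{eq:levi}
\left|\frac{p_{m-r}(z,\omega)}{p_m(z,\omega)}\right|\leq\frac{B}{|\im z|^r},\qquad z\in\IC\setminus\IR,\quad\omega\in\IR^\nu,\quad r=1,\ldots,m.
\end{equation}

The next lemma is the known half of Theorem \ref{thm:main} (cf.\ \cite{ABG1,Ts2}). We include the proof.

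\begin{lemma}[Asymptotic expansion along a ray]\label{lem:expansion}
Let $u=\cE(Q/P)$ and $\xi\neq0$. For every $\varphi\in\cC_c^\infty(\IR^n)$ and $M\in\IN$,
\begin{equation}\label{eq:expansion}
\widehat{\varphi u}(\lambda\xi)=\sum_{j<M}\langle u_{\xi,j},\varphi\rangle\lambda^{-j}+O(\lambda^{-M}),\qquad\lambda\to+\infty.
\end{equation}
In particular, $\supp u_{\xi,j}\times\{\xi\}\subset\WF(u)$, for all $j$.
\end{lemma}

\begin{proof}
Fix $\tau$ large, and write $\zeta=\eta-i\tau N$. By \eqref{eq:FL},
\begin{equation}\label{eq:shift}
\widehat{\varphi u}(\lambda\xi)=(2\pi)^{-n}\int_{\IR^n}\frac{Q(\lambda\xi+\zeta)}{P(\lambda\xi+\zeta)}\,\widehat\varphi(-\zeta)\,d\eta.
\end{equation}
Write $P(\lambda\xi+\zeta)=\lambda^d(P_\xi(\zeta)-S)$, where $S$ is a polynomial in $(1/\lambda,\zeta)$ divisible by $1/\lambda$. For large $\lambda$,
\[
c\lambda^d\leq\widetilde P(\lambda\xi)\leq C(1+|\eta|)^m\widetilde P(\lambda\xi+\eta),
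\]
with $c>0$; the second inequality is Taylor's formula. By (2), $|P_\xi-S|\geq c'(1+|\eta|)^{-m}$, and the same bound follows for $|P_\xi|$ as $\lambda\to\infty$. Hence the last term of the identity
\[
\frac1{P_\xi-S}=\sum_{l<L}\frac{S^l}{P_\xi^{l+1}}+\frac{S^L}{P_\xi^L(P_\xi-S)}
\]
is bounded by $\lambda^{-L}$ times a polynomial in $|\eta|$. Since $\widehat\varphi(-\zeta)$ decreases rapidly, we get \eqref{eq:expansion} by substituting this identity in \eqref{eq:shift}, with $L=M+q$.

If $(x,\xi)\notin\WF(u)$, the left side of \eqref{eq:expansion} decreases rapidly for all $\varphi$ supported near $x$. So every $u_{\xi,j}$ vanishes near $x$.
\end{proof}

\subsection{Constructible functions}\label{subsec:cf}
We need three results. The first extends work of Comte, Lion and Rolin \cite{CLR}.

\begin{theorem}[Integration; {\cite{CM}}]\label{thm:CM}
Let $X$ be subanalytic, and let $f$ be constructible on $X\times\IR^l$. If $f(x,\cdot)$ is integrable for every $x\in X$, then $\int f(x,y)\,dy$ is constructible on $X$.
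\end{theorem}

The second extends theorems of Tamm \cite{Ta} and of van den Dries and Miller \cite{DM}. It is proved in \cite{KO} for real log-analytic functions, which include the real and imaginary parts of a constructible function, extended by zero.

\begin{theorem}[Tamm's theorem with parameters; {\cite[Thm.\,C]{KO}}]\label{thm:KO}
Let $X$ be subanalytic, and let $F$ be constructible on $\IR\times X$. There is $L\in\IN$ such that, for every $x\in X$, if $F(\cdot,x)$ is $\cC^L$ near $0$, then it is analytic near $0$.
\end{theorem}

The third is Puiseux's theorem with a parameter \cite{Pa}, which also follows from the preparation theorem of \cite{LR}. Let $I$ be an open interval, and let $f(w,\rho)$ be subanalytic on $\IR\times I$. For every $\rho_0$ in a dense open subset of $I$, and for $w>0$ small and $\rho$ near $\rho_0$, either $f=0$ or $f=w^{e/d}A(w^{1/d},\rho)$. Here $e$ and $d>0$ are integers, and $A$ is analytic and nonzero at $(0,\rho_0)$.

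Apply this, on both sides of $w=0$, to the subanalytic functions that occur in a constructible function $F(w,\rho)$. We find that, for every $\rho_0$ in a dense open subset of $I$,
\begin{equation}\label{eq:puiseux}
F(w,\rho)=|w|^{-e}\sum_{l=0}^{l_0}A_l^\pm(|w|^{1/d},\rho)\log^l|w|,\qquad\pm w>0,
\end{equation}
near $(0,\rho_0)$, for some integers $e,d,l_0$ and functions $A_l^\pm$ analytic at $(0,\rho_0)$.

\subsection{The analytic wave front set}\label{subsec:FBI}
We use the criterion of Bros and Iagolnitzer; see \cite{Sj}. Let $v$ be a distribution with compact support, and let $\Phi$ be a positive definite quadratic form on $\IR^n$. Suppose there are $c,C>0$ such that
\begin{equation}\label{eq:FBI}
\left|\left\langle v,\,e^{-i\lambda\langle x,\eta\rangle-\lambda\Phi(x-b)}\right\rangle\right|\leq Ce^{-c\lambda},\qquad\lambda\geq1,
\end{equation}
for all $(b,\eta)$ in a neighbourhood of $(x_0,\xi_0)$. Then $(x_0,\xi_0)\notin\WF_A(v)$. A linear change of coordinates reduces this to the usual case $\Phi(x)=|x|^2/2$.

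\section{A plane wave formula with lower order terms}\label{sec:plane}

The goal of this section is Theorem \ref{thm:constr}, which we deduce from an integral formula for $E$. The same formula shows that the supports of the localizations are cones.

\subsection{Partial fractions with bounded coefficients}
Decompositions of the lower order terms of the following kind go back to Peyser \cite{Pe}; see also M\"unster \cite{Mu}. We give a proof, because we need both a uniform bound and semialgebraic dependence.

\begin{lemma}[Bounded partial fractions]\label{lem:fractions}
Let $1\leq r\leq m$, let $c_1\leq\cdots\leq c_m$ be real, and let $g(z)=f(z)/\prod_{j=1}^m(z-c_j)$, where $f$ is a polynomial of degree at most $m-r$. Suppose that $|g(z)|\leq B|\im z|^{-r}$ on $\IC\setminus\IR$. Then
\[
g(z)=\sum_{l=1}^{m-r+1}\frac{a_l}{(z-c_l)\cdots(z-c_{l+r-1})},\qquad|a_l|\leq C_mB,
\]
where $C_m$ depends only on $m$. The $a_l$ can be chosen as semialgebraic functions of the $c_j$ and the coefficients of $f$.
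\end{lemma}

\begin{proof}
We use induction on $m$, with $r$ fixed. If $m=r$, then $f$ is a constant, and $|f|\leq B$, as we see by letting $z\to i\infty$. Suppose that $m>r$, and set $\delta=c_{r+1}-c_1$.

If $\delta=0$, the denominator of $g$ vanishes to order greater than $r$ at $c_1$, while $g$ has a pole of order at most $r$. So $f(c_1)=0$, and we set $a_1=0$.

If $\delta>0$, consider $\gamma(z)=g(z)\prod_{j\leq r}(z-c_j)=f(z)/\prod_{j>r}(z-c_j)$. This function is holomorphic in the disc $|z-c_1|<\delta$, where $|\gamma(z)|\leq(2\delta)^rB|\im z|^{-r}$. On a circle $|z-c_1|=\rho<\delta$, we have $|(z-c_1)^2-\rho^2|=2\rho|\im z|$. The maximum principle for $((z-c_1)^2-\rho^2)^r\gamma(z)$ gives $|\gamma(c_1)|\leq(4\delta/\rho)^rB$. We set $a_1=\gamma(c_1)$, so that $|a_1|\leq4^rB$.

In both cases, $f-a_1\prod_{j>r}(z-c_j)$ vanishes at $c_1$. Therefore $g-a_1/\prod_{j\leq r}(z-c_j)$ can be written with denominator $\prod_{j\geq2}(z-c_j)$ and numerator of degree at most $m-1-r$. It is bounded by $(1+4^r)B|\im z|^{-r}$, so the inductive hypothesis applies. Every step of the construction is semialgebraic.
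\end{proof}

\subsection{The formula}
Let $P$ be hyperbolic of degree $m\geq1$, with $p_m(N)=1$. Let $\mathbb S\subset\IR^\nu$ be the unit sphere, with its surface measure $d\omega$ (counting measure if $\nu=1$). For $\omega\in\mathbb S$, let $c(\omega)=(c_1(\omega),\ldots,c_m(\omega))$ list the roots of $p_m(\cdot,\omega)$ in increasing order.

By \eqref{eq:levi}, Lemma \ref{lem:fractions} applies to each $p_{m-r}(\cdot,\omega)/p_m(\cdot,\omega)$. Let $a(\omega)=(a_{rl}(\omega))$ be the vector of all the resulting coefficients. It has at most $m^2$ entries. Both $c(\omega)$ and $a(\omega)$ are bounded and semialgebraic; we do not need $a(\omega)$ to be continuous. By homogeneity, for $\sigma>0$ and $X_j=(z-\sigma c_j(\omega))^{-1}$,
\begin{equation}\label{eq:X}
\frac1{P(z,\sigma\omega)}=\frac{X_1\cdots X_m}{1+\sum_{r,l}a_{rl}(\omega)X_l\cdots X_{l+r-1}}.
\end{equation}

Regard $a$ and $X$ as independent variables. Define polynomials $b_\alpha(a)$, $\alpha\in\IN^m$, and a function $G(t,a)$, $t\in\IC^m$, by
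\[
\Big(1+\sum_{r,l}a_{rl}X_l\cdots X_{l+r-1}\Big)^{-1}=\sum_\alpha b_\alpha(a)X^\alpha,\qquad
G(t,a)=i^m\sum_\alpha b_\alpha(a)\frac{(it)^\alpha}{\alpha!}.
\]
If all $|a_{rl}|\leq A$, where $A\geq1$, then Cauchy's inequalities on the polydisc of radius $(2m^2A)^{-1}$ give
\begin{equation}\label{eq:b}
|b_\alpha(a)|\leq2(2m^2A)^{|\alpha|}.
\end{equation}
So $G$ is an entire function of $(t,a)$, depending only on $m$. For such $a$, we have $|G(t,a)|\leq2e^{2m^2A|t|}$, where $|t|=\sum|t_j|$.

The distribution $\int_0^\infty\sigma^{\nu-1}e^{i\sigma s}\,d\sigma$ is a multiple of $(s+i0)^{-\nu}$. Hence there is a constant $\gamma_\nu$ such that the continuous function $h(s)=\gamma_\nu s^\nu\log(s+i0)$ satisfies
\begin{equation}\label{eq:h}
h^{(2\nu)}(s)=(2\pi)^{-\nu}\int_0^\infty\sigma^{\nu-1}e^{i\sigma s}\,d\sigma.
\end{equation}

Finally, let $\Sigma=\{\theta\in[0,1]^m:\sum\theta_j=1\}$, with the measure $d\theta=d\theta_1\cdots d\theta_{m-1}$ (a unit mass if $m=1$). Write $x=(x_1,x')$, and let $\Delta'$ be the Laplacian in $x'$.

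\begin{proposition}[Plane wave formula]\label{prop:plane}
We have $E=(\Delta')^\nu f$, where $f(x)=0$ for $x_1\leq0$, and, for $x_1>0$,
\begin{equation}\label{eq:f}
f(x)=x_1^{m-1}\int_{\mathbb S}\int_\Sigma G\big(x_1\theta,a(\omega)\big)\,h\big(\langle x',\omega\rangle+x_1\langle c(\omega),\theta\rangle\big)\,d\theta\,d\omega.
\end{equation}
\end{proposition}

For homogeneous $P$, the factor $G$ is constant, and this is a form of the classical plane wave decomposition underlying the Herglotz--Petrovsky formulas.

\begin{proof}
If $\im w<0$, then $w^{-k-1}=i\int_0^\infty e^{-itw}(it)^k\,dt/k!$. Let $A\geq1$ bound the entries of $a(\omega)$, and let $\im z=-\tau$, with $\tau>2m^2A$ large. By \eqref{eq:X} and \eqref{eq:b}, we can integrate term by term to get
\[
\frac1{P(z,\sigma\omega)}=\int_{[0,\infty)^m}G(t,a(\omega))\,e^{-iz|t|+i\sigma\langle c(\omega),t\rangle}\,dt.
\]
Substitute this in \eqref{eq:FL}, with $\zeta=(z,\sigma\omega)$. The resulting integral converges absolutely. Fourier inversion in $z$ gives
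\[
\langle E,\varphi\rangle=\int_{\mathbb S}\int_{[0,\infty)^m}G(t,a(\omega))\,I(t,\omega)\,dt\,d\omega,
\]
where
\[
I(t,\omega)=(2\pi)^{-\nu}\int_0^\infty\sigma^{\nu-1}\left(\int\varphi(|t|,x')\,e^{i\sigma(\langle x',\omega\rangle+\langle c(\omega),t\rangle)}\,dx'\right)d\sigma.
\]
By \eqref{eq:h}, and since $\omega$ is a unit vector,
\[
I(t,\omega)=\int h\big(\langle x',\omega\rangle+\langle c(\omega),t\rangle\big)\,\big((\Delta')^\nu\varphi\big)(|t|,x')\,dx'.
\]
The substitution $t=x_1\theta$, $dt=x_1^{m-1}dx_1\,d\theta$, completes the proof.
\end{proof}

\subsection{Constructibility and supports}
We call a hyperbolic polynomial \emph{normalized} if $p_m(N)=1$ and \eqref{eq:levi} holds with $B=1$. Given any hyperbolic $P$, the polynomial $\varepsilon^mP(\zeta/\varepsilon)/p_m(N)$ is normalized for small $\varepsilon>0$. If we also replace $Q(\zeta)$ by $Q(\zeta/\varepsilon)$, then $u(x)=\cE(Q/P)$ is replaced by a constant multiple of $u(\varepsilon x)$. Theorem \ref{thm:constr} is trivial for $m=0$, so it follows from the next statement.

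\begin{proposition}[Uniform constructibility]\label{prop:family}
Fix $n$, $m\geq1$, $q$ and $R>0$. Let $\Pi$ be the set of pairs $(P,Q)$, where $P$ is normalized of degree $m$ and $\deg Q\leq q$. There is a constructible family indexed by $\Pi$ which coincides with $\cE(Q/P)$ on $\{|x|<R\}$.
\end{proposition}

\begin{proof}
The set $\Pi$ is semialgebraic, by the Tarski--Seidenberg theorem. The vectors $c$ and $a$ are semialgebraic functions of $(\omega,P)$, and $a$ is bounded independently of $(\omega,P)$, by Lemma \ref{lem:fractions}. For $|x|<R$, the entire function $G$ in \eqref{eq:f} is therefore evaluated on a fixed compact set. So the real and imaginary parts of $G(x_1\theta,a)$ are subanalytic in $(x,\theta,\omega,P)$. The factor involving $h$ is constructible.

For fixed $P$, the integrand is bounded. After parametrizing $\mathbb S$ semialgebraically, we conclude from Theorem \ref{thm:CM} that $f\cdot1_{\{|x|<R\}}$ is constructible in $(x,P)$. It is bounded for each $P$. The required family is $Q(D)(\Delta')^\nu(f\cdot1_{\{|x|<R\}})$.
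\end{proof}

By a \emph{cone} we mean a set invariant under all dilations $x\mapsto\varepsilon x$, $\varepsilon>0$.

\begin{lemma}[Supports are cones]\label{lem:cone}
If $P$ is hyperbolic, then the support of $u=\cE(Q/P)$ is a cone. In particular, each $\supp u_{\xi,j}$ is a cone.
\end{lemma}

\begin{proof}
If $P$ is constant, then $\supp u\subset\{0\}$. Otherwise, we can assume that $p_m(N)=1$. We have $h(\varepsilon s)=\varepsilon^\nu(h(s)+\gamma_\nu s^\nu\log\varepsilon)$, and $G$ is entire. By \eqref{eq:f}, $f(\varepsilon x)$ extends holomorphically in $\varepsilon$ to $\{\re\varepsilon>0\}$, and the extension is locally bounded in $(\varepsilon,x)$. It follows that $\langle u(\varepsilon\,\cdot),\varphi\rangle$ is analytic in $\varepsilon>0$, for every test function $\varphi$.

Let $x_0\notin\supp u$. Choose an open ball $V$ about $x_0$ such that $u=0$ on $\varepsilon V$ for all $\varepsilon$ near $1$. If $\varphi\in\cC_c^\infty(V)$, then $\langle u(\varepsilon\,\cdot),\varphi\rangle$ vanishes near $\varepsilon=1$, hence for all $\varepsilon>0$. Thus $\varepsilon x_0\notin\supp u$.

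The last assertion follows, since the powers of $P_\xi$ are hyperbolic.
\end{proof}

\section{Decay along a single ray}\label{sec:ray}

Here we prove Theorem \ref{thm:ray}. Hyperbolicity plays no part in this section.

\begin{lemma}[From averages to generic parameters]\label{lem:average}
Let $I$ be an open interval, let $F(w,\rho)$ be continuous and constructible on $\IR\times I$, and let $L\in\IN$. Suppose that $F_\psi(w):=\int F(w,\rho)\psi(\rho)\,d\rho$ is $\cC^L$ near $0$, for every $\psi\in\cC_c^\infty(I)$. Then $F(\cdot,\rho)$ is $\cC^L$ near $0$, for every $\rho$ in a dense open subset of $I$.
\end{lemma}

\begin{proof}
Consider a point $\rho_0$ at which \eqref{eq:puiseux} holds. For $\rho$ in a small interval $I_0$ about $\rho_0$, and for small $\pm w>0$, we have a convergent expansion
\[
F(w,\rho)=\sum_{\beta,l}a^\pm_{\beta l}(\rho)\,|w|^\beta\log^l|w|,
\]
with analytic coefficients. The exponents $\beta\in\frac1d\mathbb Z$ are bounded below, and $l\leq l_0$. For $\psi\in\cC_c^\infty(I_0)$, the function $F_\psi$ has an expansion of the same form, with coefficients $\int a^\pm_{\beta l}\psi$.

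By hypothesis, $F_\psi$ is a polynomial plus $o(|w|^L)$. By uniqueness of asymptotic expansions, its coefficients with $\beta\leq L$ satisfy the following linear conditions: they vanish unless $\beta\in\IN$ and $l=0$, and in that case the coefficients on the two sides differ by the factor $(-1)^\beta$. Since $\psi$ is arbitrary, the $a^\pm_{\beta l}(\rho)$ satisfy the same conditions, for every $\rho\in I_0$.

Thus, for small $w\neq0$, $F(w,\rho)$ is a polynomial in $w$ plus a convergent sum of terms with $\beta>L$. The derivatives of this sum up to order $L$ tend to $0$ with $w$. Since $F$ is continuous, $F(\cdot,\rho)$ is $\cC^L$ near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ray}]
The distributions $u_\mu(x_0+\delta Ox)$, where $x_0\in\IR^n$, $\delta>0$ and $O$ is orthogonal, again form a constructible family. So it is enough to find $M$ such that $(0,e_1)\notin\WF_A(u_\mu)$ whenever \eqref{eq:decay} holds with $\xi=e_1$ and $U$ the open unit ball. Write $x=(s,y)\in\IR\times\IR^\nu$, and let $k$ be as in \eqref{eq:family}. Each $u_\mu$ acts on $\cC^k$ functions with compact support.

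\medskip\noindent
\emph{Step 1. Choice of $M$.}
Let $I=(1/4,1/2)$, $Z=(2,3)^\nu$ and $\Omega=\{z\in\IC:3/2<|z|<4\}$. For $\rho\in I$, $z\in\Omega^\nu$ and $\im w\geq0$, set
\[
\chi_\rho(x)=\max(\rho-|x|^2,0)^{k+1},\qquad\phi_z(y)=\prod_{j=1}^\nu\frac1{z_j-y_j},\qquad K(w)=w^{k+1}\log w,
\]
where $0\leq\arg w\leq\pi$ and $K(0)=0$. Both $\chi_\rho$ and $K$ are $\cC^k$, and $K^{(k+2)}(w)=(k+1)!/w$ for $\im w>0$. Define
\begin{equation}\label{eq:F}
F(w,\rho,z,\mu)=\big\langle u_\mu,\ \chi_\rho(x)\,\phi_z(y)\,K(w-s)\big\rangle.
\end{equation}
By \eqref{eq:family}, this is a sum of integrals of bounded functions over the unit ball. For fixed $\mu$, it is continuous in $(w,\rho,z)$, bounded for $|w|\leq1$, and holomorphic in $(w,z)$ where $\im w>0$.

For real $w$ and $z\in Z$, the integrands are constructible in all the variables. By Theorem \ref{thm:CM}, $F$ is constructible on $\IR\times I\times Z\times\Pi$. Let $L$ be the integer that Theorem \ref{thm:KO} associates to $F$, and set $M=L+2$.

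From now on, we fix $\mu$ such that $u=u_\mu$ satisfies \eqref{eq:decay}, and we omit $\mu$ from the notation.

\medskip\noindent
\emph{Step 2. Analyticity for a generic radius.}
Let $z\in Z$ and $\psi\in\cC_c^\infty(I)$. The integral $\int\chi_\rho(x)\psi(\rho)\,d\rho$ is a smooth function of $|x|^2$, being a convolution with $\psi$. Therefore
\[
\varphi(x):=\phi_z(y)\int\chi_\rho(x)\psi(\rho)\,d\rho
\]
belongs to $\cC_c^\infty(U)$. Set $F_\psi(w)=\int F(w,\rho,z)\psi(\rho)\,d\rho$. For $\im w>0$,
\[
\frac{F_\psi^{(k+2)}(w)}{(k+1)!}=\Big\langle\varphi u,\frac1{w-s}\Big\rangle=-i\int_0^\infty e^{i\lambda w}\,\widehat{\varphi u}(\lambda e_1)\,d\lambda.
\]
By \eqref{eq:decay}, the right side is $\cC^L$ up to the real axis, so $F_\psi$ is $\cC^L$ on $\IR$. Lemma \ref{lem:average} and the choice of $L$ now give the following. For each $z\in Z$, the function $F(\cdot,\rho,z)$ on $\IR$ is analytic near $0$, for all $\rho$ in a dense open subset of $I$.

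\medskip\noindent
\emph{Step 3. Uniformity in $z$.}
For an integer $l\geq1$, let $Y_l$ be the set of $(\rho,z)\in I\times Z$ such that $F(\cdot,\rho,z)$ extends from $(-1/l,1/l)$ to a holomorphic function on $\{|w|<1/l\}$, bounded by $l$. By Montel's theorem, $Y_l$ is closed in $I\times Z$. By Step 2, every fibre of $\bigcup Y_l$ over $Z$ is non-meagre in $I$. By the Kuratowski--Ulam theorem, $\bigcup Y_l$ is non-meagre, so some $Y_l$ has an interior point.

Fix this $l$. Fix also $\rho$ and a product $Z'\subset Z$ of nondegenerate closed intervals, with $\{\rho\}\times Z'\subset Y_l$. For $z\in Z'$, the extension agrees with \eqref{eq:F} on the upper half-disc, since the two have the same values on the real diameter.

We pass from $Z'$ to the torus $T=\{|z_1|=\cdots=|z_\nu|=2\}$ by a classical argument of Hartogs type. Let $\varepsilon=1/(4l)$, and expand
\[
F(w,\rho,z)=\sum_{j\geq0}F_j(z)(w-i\varepsilon)^j.
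\]
The $F_j$ are holomorphic on $\Omega^\nu$. By Cauchy's inequalities, there is $C$ such that
\[
|F_j|\leq C\varepsilon^{-j}\ \text{ on }\Omega^\nu,\qquad|F_j|\leq C(3\varepsilon)^{-j}\ \text{ on }Z'.
\]
Apply the two-constants theorem in each of the variables $z_1,\ldots,z_\nu$ in turn. We obtain $\kappa>0$, independent of $j$, such that $|F_j|\leq C(3^\kappa\varepsilon)^{-j}$ on $T$. So the series converges on the disc $|w-i\varepsilon|<3^\kappa\varepsilon$, locally uniformly in $w$ and uniformly in $z\in T$. This disc contains $0$.

Now let $v=\chi_\rho u$, and consider its Cauchy transform
\[
H(w,z)=\Big\langle v,\frac{\phi_z(y)}{w-s}\Big\rangle,\qquad w\in\IC\setminus[-1,1],\quad z\in T.
\]
For $\im w>0$, we have $(k+1)!\,H=\partial_w^{k+2}F$. Hence there is $r\in(0,1)$ such that $H$ continues holomorphically in $w$ from the upper half-plane to a neighbourhood of $\{|w|\leq r\}$. The continuation is continuous in $(w,z)$, $z\in T$.

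\medskip\noindent
\emph{Step 4. Deformation of the contour.}
Let $\delta=r^2/16$, and let $\Gamma_0$ be the positively oriented boundary of the rectangle with vertices $\pm2\pm i\delta$. The support of $v$ lies in the unit ball. So, for every entire function $\Theta$ on $\IC^n$, Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
\langle v,\Theta\rangle=(2\pi i)^{-n}\int_{\Gamma_0}\int_TH(w,z)\,\Theta(w,z)\,dz\,dw.
\end{equation}
Replace the segment from $r/2+i\delta$ to $-r/2+i\delta$ in the top side of $\Gamma_0$ by the polygonal path through $r/2-i\delta$ and $-r/2-i\delta$. On this new path, use the continuation of $H$ from above. Then \eqref{eq:cauchy} still holds for the resulting contour $\Gamma$, and $H$ is bounded on $\Gamma\times T$.

At each point of $\Gamma$, either $\im w=-\delta$, or $|\re w|\geq r/2$ and $|\im w|\leq\delta$. In both cases,
\[
\re(-iw-w^2)=\im w+(\im w)^2-(\re w)^2<0.
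\]
By compactness, there are $c,\varepsilon'>0$ such that, with $\Phi(s,y)=s^2+\varepsilon'\sum y_j^2$,
\[
\re\big(-i\langle(w,z),\eta\rangle-\Phi((w,z)-b)\big)\leq-c\quad\text{on }\Gamma\times T,
\]
for all $(b,\eta)$ near $(0,e_1)$. Taking $\Theta(x)=e^{-i\lambda\langle x,\eta\rangle-\lambda\Phi(x-b)}$, we get \eqref{eq:FBI}. Thus $(0,e_1)\notin\WF_A(v)$. Since $\chi_\rho$ is analytic and nonzero near $0$, it follows that $(0,e_1)\notin\WF_A(u)$.
\end{proof}

\section{Proof of the localization theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $m=0$, then $u$ is supported at the origin, and the result is clear with $J=0$. Suppose that $m\geq1$. By \eqref{eq:expansion}, replacing $u(x)$ by $u(\varepsilon x)$ replaces $u_{\xi,j}(x)$ by $\varepsilon^ju_{\xi,j}(\varepsilon x)$. So \eqref{eq:main} is invariant under dilation, and we can assume that $P$ is normalized.

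For $R>0$, let $M(R)$ be the integer that Theorem \ref{thm:ray} associates to the family of Proposition \ref{prop:family}. It depends only on $n,m,q$ and $R$. Set $J=M(1)-1$.

Fix $\xi\neq0$. Let $W$ and $W_A$ be the fibres of $\WF(u)$ and $\WF_A(u)$ over $\xi$. For $M\in\IN$, let $S_M=\bigcup_{j<M}\supp u_{\xi,j}$. All these subsets of $\IR^n$ are closed, and Lemma \ref{lem:expansion} gives
\begin{equation}\label{eq:easy}
S_M\subset W\subset W_A,\qquad\text{for all }M.
\end{equation}
Let $U=\{|x|<R\}\setminus S_{M(R)}$. By \eqref{eq:expansion}, $\widehat{\varphi u}(\lambda\xi)=O(\lambda^{-M(R)})$ for every $\varphi\in\cC_c^\infty(U)$. By Theorem \ref{thm:ray}, $W_A$ does not meet $U$. In other words,
\begin{equation}\label{eq:hard}
W_A\cap\{|x|<R\}\subset S_{M(R)}.
\end{equation}

Since $R$ is arbitrary, \eqref{eq:easy} and \eqref{eq:hard} show that $W_A=W=\bigcup_MS_M$. By Lemma \ref{lem:cone}, this set is a cone, and so is $S_{J+1}$. By \eqref{eq:easy} and \eqref{eq:hard} with $R=1$, the two cones agree in the unit ball. They are therefore equal, which proves \eqref{eq:main}.
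\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sob}]
Write $u=u_1+u_2$, where $u_1\in H^{J+1}(\IR^n)$ and $(x,\xi)\notin\WF(u_2)$. For a test function $\varphi$, the norm of $\varphi\,e^{-i\lambda\langle\cdot,\xi\rangle}$ in $H^{-J-1}$ is $O(\lambda^{-J-1})$. Hence $\widehat{\varphi u}(\lambda\xi)=O(\lambda^{-J-1})$ for all $\varphi$ supported near $x$. By \eqref{eq:expansion}, the $u_{\xi,j}$ with $j\leq J$ vanish near $x$, and Theorem \ref{thm:main} gives the result.
\end{proof}

\end{document}
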